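\documentclass[3p,11pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfA}{\mathbf{A}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\bfI}{\mathbf{I}}
\newcommand{\bfJ}{\mathbf{J}}
\newcommand{\bfO}{\mathbf{O}}
\newcommand{\bfY}{\mathbf{Y}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfh}{\mathbf{h}}
\newcommand{\bfo}{\mathbf{o}}
\newcommand{\bfp}{\mathbf{p}}
\newcommand{\bfq}{\mathbf{q}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\bfv}{\mathbf{v}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\bfy}{\mathbf{y}}
\newcommand{\bfdelta}{\boldsymbol{\delta}}
\newcommand{\bfphi}{\boldsymbol{\varphi}}
\newcommand{\bfpsi}{\boldsymbol{\psi}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
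\newcommand{\calF}{\mathcal{F}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\rmT}{\mathrm{T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\TD}{\operatorname{TD}}
\newcommand{\abs}[1]{|{#1}|}
\newcommand{\set}[1]{\{{#1}\}}
\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\ip}[2]{\langle{#1},{#2}\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\begin{frontmatter}
\title{Polynomially many mutually unbiased bases in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Orthonormal bases for $\bbC^d$ are mutually unbiased if all inner products between vectors from distinct bases have the same modulus.
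There are at most $d+1$ such bases, and this bound is attained when $d$ is a prime power.
For general $d$, the classical construction guarantees only three.
In this paper, we prove that there is an absolute constant $c>0$ such that $\bbC^d$ contains at least $d^c$ mutually unbiased bases for every $d$.
This is the analog of Wilson's theorem on orthogonal Latin squares that Klappenecker and R\"otteler asked for in 2003.
Our construction resembles the structure of equiangular tight frames that are disjoint unions of regular simplices.
We partition each basis into groups, and write each group as the direct sum of a flat tight frame and its Naimark complement.
The tight frames are embedded according to a design, while their complements are assembled into a sparse system that accounts for the arithmetic of $d$.
The main work is to make these two parts fit exactly, at a cost that is only polynomial in the number of bases.
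\end{abstract}
\end{frontmatter}

\section{Introduction}

Let $d\geq2$ be an integer.
Orthonormal bases for $\bbC^d$ are \textit{mutually unbiased bases} (MUBs) if $\abs{\ip{\bfx}{\bfy}}^2=\frac1d$ whenever $\bfx$ and $\bfy$ lie in distinct bases.
Let $N(d)$ be the largest number of MUBs for $\bbC^d$.
If $d=\prod_ip_i^{a_i}$ is the prime factorization of $d$, then
\begin{equation}
\label{eq.classical}
1+\min_ip_i^{a_i}\leq N(d)\leq d+1.
\end{equation}
These bounds agree when $d$ is a prime power~\cite{WoottersF89}, and the lower bound follows from that case by taking tensor products~\cite{KlappeneckerR04}.
It equals $3$ whenever $d\equiv2\bmod 4$.

The lower bound in~\eqref{eq.classical} parallels MacNeish's bound for mutually orthogonal Latin squares (MOLS), which is far from the truth.
Chowla, Erd\H{o}s and Straus~\cite{ChowlaES60} showed that the number of MOLS tends to infinity with their order $n$, and Wilson~\cite{Wilson74} showed that it is eventually at least $n^{1/17}-2$.
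Klappenecker and R\"otteler~\cite[Section~4]{KlappeneckerR04} asked whether $N(d)$ also tends to infinity, and singled out an analog of Wilson's theorem as the goal.
This paper supplies that analog: there is an absolute constant $c>0$ such that
\begin{equation}
\label{eq.main}
N(d)\geq d^c\quad\text{for all }d\geq2.
\end{equation}

MUBs are used in quantum state tomography and key distribution; see~\cite{McNultyW26} for a survey of composite dimensions.
Wocjan and Beth~\cite{WocjanB05} used MOLS to obtain a bound of the form~\eqref{eq.main} when $d$ is a perfect square.
Recently, C\'ardenes Wuttig and Tindall~\cite{CardenesT26} improved on~\eqref{eq.classical} in a positive proportion of all dimensions.
In the other direction, computer-assisted proofs that $N(6)=3$ have been announced~\cite{OpenAI26,CardenesT26b}.
We know of no published lower bound beyond $3$ that holds for all large $d$.

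Our construction has a parallel in the study by Fickus, Jasper, King and Mixon~\cite{FickusJKM18} of equiangular tight frames (ETFs) that contain regular simplices.
They build a Naimark complement of an entire frame out of Naimark complements of its simplices.
In particular, their Theorem~6.1 shows that when an ETF is a disjoint union of simplices, its complement is the direct sum of a second union of simplices and a much smaller frame that has one direction for each simplex.
Each of our bases has a similar decomposition.
The larger summand is embedded along a design, as in Steiner ETFs~\cite{FickusMT12} and in~\cite{WocjanB05}.
The smaller summand is then free to interact with some additional vectors, whose number can be tuned to reach the given $d$.

In the next section, we fix notation and recall the known results that we need.
In Section~3, we convert a suitably labeled system of $k$ bases into an exact design whose size is polynomial in $k$ (Theorem~\ref{thm.spread}).
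In Section~4, we cancel arbitrary lists of unwanted inner products by altering a few vectors in real MUBs (Theorem~\ref{thm.local}).
These tools produce the larger summand in Section~5 (Theorem~\ref{thm.bulk}), and we construct the smaller one in Section~6 (Theorem~\ref{thm.core}).
In the final section, we combine the two to prove~\eqref{eq.main} (Theorem~\ref{thm.main}).

\section{Background}

\subsection{Systems of bases and Naimark complements}

Throughout, $k$ is a sufficiently large power of $2$, $[k]:=\set{1,\dotsc,k}$ and $m:=4k^2$.
All implied constants are absolute.
Inner products are conjugate-linear in the first argument, $\bfdelta_t$ denotes a standard basis vector, $\bfJ$ an all-ones matrix, and $\tr:\bbF_{2k}\rightarrow\set{0,1}$ the field trace.

A \textit{system} is a sequence of $k$ orthonormal bases for a common complex Hilbert space.
Direct sums of systems are formed basis by basis.
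For $i<j$, an \textit{edge} between bases $i$ and $j$ is a pair $(\bfx,\bfy)$ of vectors from these bases with $\ip{\bfx}{\bfy}\neq0$.
Its \textit{weight} is $m\abs{\ip{\bfx}{\bfy}}^2$, and it is \textit{real} or \textit{imaginary} if $\ip{\bfx}{\bfy}$ is.
The edges from any one vector to any other basis have total weight $m$.

All of our Hadamard matrices are real.
If the rows of a Hadamard matrix of order $n$ are split into two sets, the columns of the two resulting submatrices are flat tight frames whose direct sum is an orthogonal basis, that is, they are \textit{Naimark complements}.
When one set is a single row, the other gives a regular simplex.
We apply such matrices to groups of $n$ orthonormal vectors, taking the vectors that correspond to the two sets of rows from two different systems.
Inner products between the new vectors are then signed sums of the original ones.
We arrange for each sum to have at most two terms, and use the fact that
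\begin{equation}
\label{eq.merge}
\abs{\pm a\pm b}^2=\abs{a}^2+\abs{b}^2\quad\text{whenever }\operatorname{Re}(a\overline{b})=0.
\end{equation}
This identity also underlies the ETFs of~\cite{Renes07}.

\subsection{Transversal designs and Hadamard matrices}

A \textit{transversal design} $\TD(k,V)$ on a $V$-element set is a collection of $k$-tuples in which any two coordinates take each pair of values exactly once.
It is \textit{resolvable} if it splits into $V$ \textit{parallel classes}, in each of which every coordinate takes every value once.
In any field with at least $k$ elements, we let $\alpha_1,\dotsc,\alpha_k$ denote distinct elements.
The tuples $(u+\alpha_lv)_{l=1}^k$ then form a transversal design.
We use two existence theorems.

\begin{lemma}[\cite{Wilson74} and~\cite{Wallis76}]
\label{lem.known}
For all sufficiently large $V$ there are at least $V^{1/17}-2$ MOLS of order $V$, and so a resolvable $\TD(k,V)$ exists if $k+1\leq V^{1/17}$.
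For any integers $s>3$ and $a$ with $2^a>s^2$, there is a Hadamard matrix of order $2^as$.
\end{lemma}

The following is the construction of~\cite{WocjanB05}, with an arbitrary orthogonal matrix in place of a Hadamard matrix.

\begin{example}
\label{ex.net}
Let $q\geq k$ be a power of $2$ and let $\bfO$ be a real orthogonal matrix indexed by $\bbF_q$.
For $g,s\in\bbF_q$, let $\bfphi^l_{g,s}\in\bbR^{\bbF_q\times\bbF_q}$ have $(u,v)$th entry $\bfO(s,v)$ if $u+\alpha_lv=g$, and zero otherwise.
For each $l$ these vectors form an orthonormal basis, and for $i\neq j$,
\begin{equation}
\label{eq.net}
\ip{\bfphi^i_{g,s}}{\bfphi^j_{g',s'}}=\bfO(s,v)\bfO(s',v),\quad v=\tfrac{g+g'}{\alpha_i+\alpha_j}.
\end{equation}
When $q=2k$ and $\bfO(s,v)=(2k)^{-\frac12}(-1)^{\tr(sv)}$, we obtain $k$ real MUBs in dimension $m$.
We call a copy of this system a \textit{block}.
All of its edges have weight $1$.
\end{example}

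\section{Spreading a system over a design}

To exploit~\eqref{eq.merge}, we must distribute the vectors of many copies of a system among groups, in such a way that only prescribed edges ever join the same two groups.
We record the prescription as follows.

\begin{definition}
Let $\calB$ and $\calF$ be sets whose cardinalities are powers of $2$, with $\abs{\calF}\geq k$, and call the members of $\calS:=\calB\times\calF\times\calF$ \textit{slots}.
A system is \textit{$D$-slotted} if:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item it is a direct sum of systems, in each of which at most $D$ vectors are declared \textit{special};
\item each vector $\bfx$ has a \textit{layer} $b_\bfx\in\calB$ and a \textit{position} $f_\bfx\in\calF$, and each edge has a slot;
\item any edge $(\bfx,\bfy)$ with no special end has $b_\bfx=b_\bfy$ and lies in its \textit{default slot} $(b_\bfx,f_\bfx,f_\bfy)$.
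\end{enumerate}
\end{definition}

The next result is a variant of Wilson's block spreading~\cite{Wilson74b}.
Prescribing the slots of all edges by linear algebra would require a vector space whose dimension grows with $k$.
Because only the edges at special vectors leave their default slots, we can use polynomials of degree $D$ instead.

\begin{theorem}
\label{thm.spread}
Take a $D$-slotted system with $\abs{\calS}>(k+D)D^2$.
There are sets $\Gamma$ and $\calP$ with
\begin{equation*}
\abs{\Gamma}=\abs{\calF}\abs{\calS}^{D+2},\quad\abs{\calP}=\abs{\Gamma}^2/\abs{\calS},
\end{equation*}
maps $\sigma_{ij}:\Gamma^2\rightarrow\calS$ for $i<j$, and for each vector $\bfx$ a map $\pi_\bfx:\calP\rightarrow\Gamma$ with fibers of equal size, that have the following property.
If $(\bfx,\bfy)$ is an edge between bases $i$ and $j$, then $(\pi_\bfx,\pi_\bfy)$ maps $\calP$ bijectively onto the preimage under $\sigma_{ij}$ of the slot of $(\bfx,\bfy)$.
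\end{theorem}

\begin{proof}
Regard $\calF$ as a field, and identify $\calB\times\calF^2$ with a field $K$.
Let $K_D$ be the set of polynomials in $T$ over $K$ of degree at most $D$, and let $\Gamma:=\calF\times K\times K_D$.
Given $(\phi,\xi,\gamma)$ and $(\phi',\xi',\gamma')$ in $\Gamma$, put
\begin{equation}
\label{eq.color}
\kappa:=\tfrac{\xi-\xi'}{\alpha_i-\alpha_j},\qquad
(b,u',v'):=\tfrac{(\gamma-\gamma')(\kappa)}{\alpha_i-\alpha_j}\in K,
\end{equation}
and let $\sigma_{ij}$ take the value $(b,\phi-u'-\alpha_iv',\phi'-u'-\alpha_jv')$ at this pair.
For fixed $\phi,\phi',\xi,\xi'$, the slots correspond bijectively to the values of $(\gamma-\gamma')(\kappa)$.

Write $\alpha_\bfx:=\alpha_l$ when $\bfx$ is in basis $l$, and let $o_\bfx:=0$ when $\bfx$ is not special.
In each summand, choose $o_\bfx\in K$ for the special vectors so that, for every $\bfy$, the values
\begin{equation*}
\kappa_{\bfx\bfy}:=\tfrac{o_\bfx-o_\bfy}{\alpha_\bfx-\alpha_\bfy}
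\end{equation*}
are nonzero and distinct as $\bfx$ ranges over the special vectors outside the basis of $\bfy$.
This excludes the solutions of at most $(k+D)D^2<\abs{K}$ nontrivial linear equations, and so is possible.
Let $\calP:=\calF^2\times K^2\times K_D\times K_{D-1}$, and define
\begin{equation*}
\pi_\bfx(u,v,\xi_0,\kappa_0,\gamma_0,\omega)
:=\bigl(f_\bfx+u+\alpha_\bfx v,\ \ \xi_0+\alpha_\bfx\kappa_0+o_\bfx,\ \ \gamma_0+[\alpha_\bfx(T-\kappa_0)-o_\bfx]\omega+a_\bfx\bigr),
\end{equation*}
where the polynomials $a_\bfx\in K_D$ depend on $(u,v,\kappa_0)$ and are chosen below.
For fixed $(v,\kappa_0,\omega)$, this is a bijective function of $(u,\xi_0,\gamma_0)$.
Thus the fibers of $\pi_\bfx$ have equal size.

For an edge $(\bfx,\bfy)$, the map $(u,v,\xi_0,\kappa_0)\mapsto(\phi,\phi',\xi,\xi')$ induced by $(\pi_\bfx,\pi_\bfy)$ is a bijection.
Moreover, $\kappa=\kappa_0+\kappa_{\bfx\bfy}$ and
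\begin{equation*}
\gamma-\gamma'=(\alpha_\bfx-\alpha_\bfy)(T-\kappa)\omega+a_\bfx-a_\bfy.
\end{equation*}
As $(\gamma_0,\omega)$ varies, $(\gamma,\gamma')$ therefore runs once through all pairs with $(\gamma-\gamma')(\kappa)=(a_\bfx-a_\bfy)(\kappa)$.
It remains to make $(a_\bfx-a_\bfy)(\kappa_0+\kappa_{\bfx\bfy})$ equal the value that corresponds to the slot of $(\bfx,\bfy)$.
This value depends only on the edge and on $(u,v)$.

For nonspecial $\bfy$, we require $a_\bfy(\kappa_0)=\alpha_\bfy\cdot(b_\bfy,u,v)$.
An edge with no special end then has $(b,u',v')=(b_\bfy,u,v)$ in~\eqref{eq.color}, which gives its default slot.
Now choose the polynomials in each summand one at a time, starting with the special vectors.
Each remaining edge prescribes the value at $\kappa_0+\kappa_{\bfx\bfy}$ of the polynomial $a_\bfy$ of its later end.
Every polynomial is thus prescribed at no more than $D+1$ distinct points, and exists by interpolation.
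\end{proof}

\section{Modifying real mutually unbiased bases}

In this section, $1\leq\lambda<\frac32$.
We will eventually need to arrange edges into pairs of total weight $\lambda$.
To supply the partners, we alter a bounded number of vectors in a direct sum of blocks.

Fix $i\neq j$.
Choose two-dimensional $\bbF_2$-subspaces $W,W'$ of $\bbF_{2k}$ for which the pairing $\tr(sg/(\alpha_i+\alpha_j))$ on $W\times W'$ is nondegenerate.
In a block, call $\set{\bfphi^i_{0,s}}_{s\in W}$ and $\set{\bfphi^j_{g,0}}_{g\in W'}$ \textit{distinguished}.
By~\eqref{eq.net}, the inner products of any vector outside basis $i$ with the first four of these are $\pm m^{-\frac12}$ times a character of $W$.
Each character occurs $\frac m4$ times in each basis, and once among the distinguished vectors of basis $j$.
The same holds with $i,W$ and $j,W'$ interchanged.

Now take a direct sum of $s$ blocks, and let $\calU_i$ and $\calU_j$ be the spans of its distinguished vectors.
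Let $\hat{\bfH}:=\frac1{\sqrt2}\left[\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right]$ and let $\set{\bfh_t}_{t=1}^{4s}$ be the columns of $\bfH:=\bfI_s\otimes\hat{\bfH}\otimes\hat{\bfH}$.
We give $\calU_i$ and $\calU_j$ coordinates in $\bbC^{4s}$ by sending their distinguished vectors to $\set{\bfh_t}$ and $\set{\bfdelta_t}$, respectively.
Under a suitable ordering, $\sqrt m$ times the inner product of $\bfx\in\calU_i$ and $\bfy\in\calU_j$ is twice the inner product of their coordinate vectors.
Furthermore, for each $t$, every basis other than $i$ has $\frac m4$ vectors whose inner products with $\calU_i$ are those of $\pm\bfdelta_t\in\calU_j$.
Likewise, every basis other than $j$ has $\frac m4$ vectors whose inner products with $\calU_j$ are those of $\pm\bfh_t\in\calU_i$.
We \textit{modify} these blocks by choosing new orthonormal bases for $\calU_i$ and $\calU_j$.

\begin{lemma}
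\label{lem.pieces}
Let $e_0,\dotsc,e_7\geq0$ sum to $4$.
A sum of two blocks has the following modifications, in which all edges not listed have weight $1$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item A \emph{single piece at $i$}, in which each $e_t$ occurs as a weight $2m$ times between basis $i$ and each other basis.
\item A \emph{double piece at $\set{i,j}$}, in which each $e_t$ occurs $4m-16$ times between bases $i$ and $j$, and $2m$ times between either of them and each other basis.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]$, $Z=\left[\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right]$ and $R=XZ$.
Let $\bfO$ be the linear combination, with coefficients $\sqrt{e_t}$, of the Kronecker products
\begin{equation*}
III,\quad RIX,\quad RIZ,\quad IXR,\quad IZR,\quad XRI,\quad ZRI,\quad RRR.
\end{equation*}
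This is the classical orthogonal design of order $8$.
These signed permutation matrices have disjoint supports, and the last seven are skew-symmetric and anticommute.
Thus $\bfO^\rmT\bfO=4\bfI$, and each $e_t$ occurs eight times as the square of an entry of $\bfO$.
Conjugation by $\bfH$ permutes the list up to sign, and so the same is true of $\bfH\bfO\bfH$.

For (a), apply the orthogonal matrix $\frac12\bfO\bfH$ to the basis for $\calU_i$.
The new vectors are the columns of $\frac12\bfO$, and so each squared entry of $\bfO$ occurs as a weight $\frac m4$ times toward each other basis.
For (b), apply this same matrix to the basis for $\calU_j$ as well.
The new weights at $\calU_j$ are the squared entries of $\bfH\bfO\bfH$, while the inner products between the two sets of distinguished vectors are unchanged.
Between bases $i$ and $j$, each $e_t$ therefore occurs $2\cdot8(\frac m4-1)$ times.
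\end{proof}

The deficit of $16$ in (b) allows us to treat each pair of bases separately.
We link pieces together by passing a remainder from each to the next, in the manner of spectral tetris~\cite{CasazzaFMWZ11}.
Below, zeros may be freely added to or deleted from a list of weights.

\begin{theorem}
\label{thm.local}
Let $t$ and $H\geq mk(t+m)$ be positive integers.
For each $\set{i,j}$, let $L_{ij}$ be a list of $t$ numbers in $[0,\lambda]$ whose sum is $H\lambda$ modulo $1$.
Then there is a collection of at most $kH$ single and double pieces with the following property.
For each $\set{i,j}$, the weights between bases $i$ and $j$ of the edges at modified vectors, together with $16$ copies of $L_{ij}$, can be arranged into some ones and $16H$ pairs of sum $\lambda$.
Here, every entry of these copies is paired with a weight from a piece.
\end{theorem}

\begin{proof}
Suppose $x_1,\dotsc,x_h\in[0,\lambda]$ satisfy $\sum_ax_a+h\lambda\in\bbZ$.
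Let $y_0:=0$, and recursively choose $y_a\in[0,1)$ so that $x_a+(\lambda-y_{a-1})+y_a$ is an integer.
Summing over $a$ gives $y_h=0$.
Each of these integers lies in $[0,3]$, and so $(x_a,\lambda-y_{a-1},y_a)$ extends by zeros and ones to eight numbers of sum $4$.
We call the corresponding $h$ single pieces, or $h$ double pieces, a \textit{chain} of length $h$ for the $x_a$.
Its parameters consist of the $x_a$, $h$ pairs of sum $\lambda$, and some zeros and ones.
A shorter list may first be padded with zeros.

Let $t':=t+\frac m4$.
Choose an integer $h_1\in[t',t'+\frac m4)$ so that $g:=\frac4m(H+h_1)$ is an integer, and let $h_2:=g-(k-1)(t'+h_1)$.
Since $g\geq4k(t+m)$, we have $h_2>(k-1)t'$.
Let $w\in[0,1)$ satisfy $w\equiv-g\lambda\bmod1$, and form $L'_{ij}$ by appending $\frac m4$ copies of $w$ to $L_{ij}$.
The sum of $L'_{ij}$ is $-h_1\lambda$ modulo $1$, and so it has a chain of $h_1$ double pieces at $\set{i,j}$.
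Next, for each $i$, list $w$ together with the numbers $\lambda-x$ for all $x$ in $L'_{ij}$ and all $j\neq i$.
This list has sum
\begin{equation*}
w+(k-1)(t'+h_1)\lambda\equiv-h_2\lambda\bmod1,
\end{equation*}
and so it has a chain of $h_2$ single pieces at $i$.
Altogether, we use at most $kg\leq kH$ pieces.

Now fix $\set{i,j}$.
The single chains at $i$ and $j$ supply $4m$ copies of $w$, which complete the $16$ copies of $L_{ij}$ to $16$ copies of $L'_{ij}$.
Including the double chain at $\set{i,j}$, each $x$ in $L'_{ij}$ thus occurs $4m$ times.
We pair these with the $4m$ copies of $\lambda-x$ from the two single chains.
For $l\notin\set{i,j}$, each $x$ in $L'_{il}$ occurs $2m$ times, and we pair these with the copies of $\lambda-x$ from the single chain at $i$.
We treat $L'_{jl}$ in the same way.
Counting also the pairs that are internal to the chains, the number of pairs is
\begin{equation*}
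4m(k-1)t'+[4m(k-1)-16]h_1+4mh_2=4mg-16h_1=16H.\qedhere
\end{equation*}
\end{proof}

We also need edges of arbitrary phase.
These can be made in conjugate pairs.

\begin{lemma}
\label{lem.port}
There is an absolute constant $s_0\geq2$ such that, for any $a\in\bbC$ with $\abs{a}^2\leq\lambda$, a sum of $s_0$ blocks has a modification with vectors $\bfx,\bar{\bfx}$ in basis $i$ and $\bfy,\bar{\bfy}$ in basis $j$ for which
\begin{equation*}
\sqrt m\ip{\bfx}{\bfy}=a,\quad\sqrt m\ip{\bar{\bfx}}{\bar{\bfy}}=\overline{a},\quad\ip{\bfx}{\bar{\bfy}}=\ip{\bar{\bfx}}{\bfy}=0,
\end{equation*}
and in which every other edge is real or imaginary with weight at most $1$.
\end{lemma}

\begin{proof}
We work in coordinates, with $s$ a large power of $2$.
Let $\bfG:=\frac12\left[\begin{smallmatrix}\operatorname{Re}a&\operatorname{Im}a\\-\operatorname{Im}a&\operatorname{Re}a\end{smallmatrix}\right]$, and let $\bfu_1,\bfu_2,\bfu_3\in\bbR^s$ be orthonormal with entries $\pm s^{-\frac12}$.
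Since $\frac12\abs{a}^2\leq1$, their span contains unit vectors $\bfv_1,\bfv_2$ with $\hat{\bfH}(b,b')\ip{\bfu_b}{\bfv_{b'}}=\bfG(b,b')$ for $b,b'\in\set{1,2}$.
Put
\begin{equation*}
\bfp_b:=\bfu_b\otimes\bfdelta_b\otimes\bfdelta_1,\qquad\bfq_b:=\bfv_b\otimes\hat{\bfH}\bfdelta_b\otimes\bfdelta_1,
\end{equation*}
so that $\ip{\bfp_b}{\bfq_{b'}}=\bfG(b,b')$.
Then $\bfx,\bar{\bfx}:=\frac1{\sqrt2}(\bfp_1\pm\rmi\bfp_2)$ and $\bfy,\bar{\bfy}:=\frac1{\sqrt2}(\bfq_1\pm\rmi\bfq_2)$ are orthonormal pairs with the stated inner products.
The vectors $\bfp_1,\bfp_2$ have disjoint supports with respect to $\set{\bfdelta_t}$, as do $\bfq_1,\bfq_2$ with respect to $\set{\bfh_t}$.
The corresponding coordinates of $\bfx,\bar{\bfx}$ and $\bfy,\bar{\bfy}$ are thus real or imaginary, and are $\rmO(s^{-\frac12})$.

The projections of $\bfq_1,\bfq_2$ onto $\set{\bfp_1,\bfp_2}^\perp$ are orthogonal, since $\bfI-\bfG^\rmT\bfG$ is a scalar matrix.
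We may therefore complete $\bfx,\bar{\bfx}$ by a real orthonormal basis for $\set{\bfp_1,\bfp_2}^\perp$ in which these projections have disjoint supports and coordinates $\rmO(s^{-\frac12})$.
Complete $\bfy,\bar{\bfy}$ in the same way.
Now apply to these two completions independent, uniformly random orthogonal maps that fix $\bfp_1,\bfp_2,\bfq_1,\bfq_2$.
All remaining edges are real or imaginary.
Each completing vector is the sum of a fixed vector of norm $\rmO(s^{-\frac12})$ and a uniformly random vector on a sphere of radius at most $1$ in dimension $4s-4$.
The probability that its inner product with an independent unit vector exceeds $\frac12$ in modulus is thus exponentially small in $s$.
There are only $\rmO(s^2)$ inner products to control, and so a suitable choice exists for large $s$.
\end{proof}

\section{Systems with prescribed inner products on a sparse set}

We now fix parameters, all of which are bounded by powers of $k$:
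\begin{equation*}
h:=4mk,\quad q:=k^{19},\quad f:=2kq^2,\quad q_0:=k^{83},\quad B:=q_0^7,\quad Q:=Bf^2,\quad\lambda_0:=1+\tfrac m{q^2}.
\end{equation*}
Let $V$ be an even integer with $\log_2V\leq k$ for which a $\TD(k,V)$ exists.
We call the members of $\calC:=\bbF_{q_0}^3\times\bbZ_V$ \textit{classes}, and call their two components \textit{coarse} and \textit{fine}.
The \textit{twin} $\bar{c}$ of a class $c$ is obtained by adding $\frac V2$ to its fine component.
A pair of classes, or of coarse components, is \textit{reserved} if the coarse components agree in at least one coordinate, and is \textit{free} otherwise.
The proportion of reserved pairs in any row or column is
\begin{equation*}
\delta:=1-(1-q_0^{-1})^3\leq3q_0^{-1}.
\end{equation*}
The goal of this section is the following result.

\begin{theorem}
\label{thm.bulk}
Let $\abs{\lambda-\lambda_0}\leq10q_0^{-1}$.
For each $i<j$ and each reserved pair $(c,e)$, let $\bfA_{ij}(c,e)\in\bbC$ satisfy $0<\abs{\bfA_{ij}(c,e)}^2\leq\lambda$.
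Assume that $\bfA_{ij}(\bar{c},\bar{e})=\pm\overline{\bfA_{ij}(c,e)}$ whenever $\bfA_{ij}(c,e)$ is not imaginary, and that in every row and column,
\begin{equation}
\label{eq.lines}
\textstyle\sum\abs{\bfA_{ij}(c,e)}^2=(1-\delta)\abs{\calC}(\lambda_0-\lambda).
\end{equation}
Then there is a $24s_0$-slotted system with $\abs{\calB}=32kB$ and $\abs{\calF}=f$, each of whose bases is partitioned into classes $c\in\calC$ of size $\abs{\calS}(1-\delta)\abs{\calC}\lambda_0/m$, such that the edges between class $c$ of basis $i$ and class $e$ of basis $j$ are as follows.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item If $(c,e)$ is free, each slot holds a real edge, an imaginary edge, or one of each, with total weight $\lambda$.
\item If $(c,e)$ is reserved, each slot holds a single edge $(\bfx,\bfy)$, and $\sqrt m\ip{\bfx}{\bfy}=\pm\bfA_{ij}(c,e)$.
\end{enumerate}
\end{theorem}

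As in absorption arguments for designs~\cite{Keevash18}, we start from a structure that is almost correct and that has room for repairs.
We first construct this structure, and then explain how to move weight within it.

\subsection{Cells}

Let $\theta:=\lambda-1$.
Our assumption on $\lambda$ implies $\abs{\theta-mq^{-2}}\leq mq^{-3}$.

\begin{lemma}
\label{lem.cell}
There is a system of dimension $f^2\lambda_0/m$, called a \emph{cell}, whose vectors have positions in a set $\calF$ of size $f$, with the following properties.
It is the direct sum of a \emph{light} system and $f^2/m^2$ blocks, some of whose vectors have been multiplied by $\rmi$.
Between any two bases, each pair of positions holds exactly one block edge and at most one light edge, each real or imaginary.
Moreover:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item A proportion $(1-\frac hq)^2$ of these pairs of positions are \emph{regular}.
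Each of these holds a light edge of weight $\theta$, and exactly one of its two edges is real.
\item At most $2f^2/q$ light edges lie in irregular pairs, and their weights are at most $1$.
\item Each block has at most $16$ \emph{marked} vectors, which meet all of its edges that lie in irregular pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bfC$ be the Kronecker product of a skew-symmetric conference matrix of order $\frac qh$ and a symmetric Hadamard matrix of order $h$.
Both exist by the usual doubling constructions, since their orders are powers of $2$.
Let $a:=(\theta/m)^{\frac12}$ and $b:=1-(q-h)a$.
Since $\abs{qa-1}\leq q^{-1}$, both $a$ and $b$ lie in $[0,m^{-\frac12}]$.
The matrix $\bfO:=\sqrt a\,\bfC+\sqrt b\,\bfI$ is orthogonal, and so Example~\ref{ex.net} gives a real system whose bases are indexed by $\bbF_q^2$.
Call a pair of its vectors regular if both factors in~\eqref{eq.net} lie in the support of $\bfC$.
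Each vector is in regular pairs with a proportion $(1-\frac hq)^2$ of any other basis, and these have weight $\theta$.
At most a proportion $\frac2q$ of all pairs are irregular and nonorthogonal, and these have weight $mab$ or $mb^2$.

Form a second real system by identifying $\bbF_q^2$ with $\bbF_{q^2/m}\times[m]$ and placing a block on each tuple of a $\TD(k,q^2/m)$.
It has exactly one edge on each pair of positions in $\bbF_q^2$.
Now permute the positions in each basis of the first system uniformly and independently.
The probability that some block has nine disjoint edges on irregular pairs is at most
\begin{equation*}
q^4(km)^{18}(4h/q)^9<1.
\end{equation*}
Fix permutations for which this does not occur.
In each block, mark the ends of a maximal set of disjoint edges on irregular pairs.

It remains to correct the phases.
Let $\calF:=\bbF_{2k}\times\bbF_q^2$, and take $\omega\in\bbF_{2k}$ with $\tr(\omega)=1$.
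For each $u,v\in\bbF_{2k}$, take a copy of each of our two systems, and multiply their $l$th bases by $\rmi^{\tr(\alpha_lv)}$.
As the first component of position, use $u+\alpha_l^2v+\alpha_l\omega$ in the first system, which we call light, and $u+\alpha_l^2v$ in the second.
Between bases $i$ and $j$, each pair of first components occurs in one copy of each system.
If these copies have parameters $v$ and $v'$, then $(\alpha_i+\alpha_j)^2(v+v')=(\alpha_i+\alpha_j)\omega$.
Thus $\tr((\alpha_i+\alpha_j)v)\neq\tr((\alpha_i+\alpha_j)v')$, meaning the edges of one copy are real and those of the other are imaginary.
\end{proof}

When we modify blocks in a cell, we form the new vectors from the original real ones, and let all other vectors keep their factors of $\rmi$.
The results of Section~4 are unaffected.

\subsection{Layers and transfers}

The group $\operatorname{AGL}(1,q_0)^3$ acts regularly on the free pairs of coarse components.
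Take the orbit of a $k$-tuple of coarse components that are pairwise free, and form its product with a $\TD(k,V)$ on $\bbZ_V$.
We call the resulting set of $k$-tuples of classes a \textit{tiling}.
In any two coordinates, it contains each free pair once and no reserved pair.
A \textit{layer} consists of a cell for each tuple $(c_l)_{l=1}^k$ of a tiling, where the $l$th basis of that cell is assigned to class $c_l$.

Fix $i<j$, and suppose that three cells have the same classes outside of bases $i$ and $j$, and have classes $(c,e)$, $(c',e)$ and $(c,e')$ in those bases.
A \textit{transfer} is the following operation.
Apply Lemma~\ref{lem.port} to $s_0$ blocks of the first cell, and reassign $\bfx$ to class $c'$ and $\bfy$ to class $e'$.
In return, reassign to $c$ one block vector in basis $i$ of the second cell, and to $e$ one block vector in basis $j$ of the third.
This preserves the class sizes.
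Since every vector has weight $m$ toward every other basis, the matrix of total weights between the classes of bases $i$ and $j$ changes by
\begin{equation}
\label{eq.switch}
\abs{a}^2(\bfdelta_c-\bfdelta_{c'})(\bfdelta_e-\bfdelta_{e'})^\rmT,
\end{equation}
and the corresponding matrices for all other pairs of bases do not change.
Apart from $(\bfx,\bfy)$, every edge still joins two classes that belong to one of the three cells.
A \textit{twin transfer} also reassigns $\bar{\bfx}$ to $\overline{c'}$ and $\bar{\bfy}$ to $\overline{e'}$, using two more cells in the same way.
Since $\ip{\bfx}{\bar{\bfy}}=\ip{\bar{\bfx}}{\bfy}=0$, its effect is the sum of two matrices of the form~\eqref{eq.switch}.

The \textit{type} of $(c,c';e,e')$ consists of the orbit of its coarse components and the fine components of $c'-c$ and $e'-e$.
If $(c,e)$, $(c',e)$ and $(c,e')$ are free, then three layers suffice to perform one transfer, with its own value of $a$, for every quadruple of this type.
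Indeed, choose $k-2$ coarse components that are free with each other and with those of $c,c',e,e'$.
This gives three coarse $k$-tuples, and we combine their orbits with a single $\TD(k,V)$ whose $i$th or $j$th coordinate is shifted as needed.
In the same way, five layers suffice for twin transfers.

Weights are corrected along $4$-cycles in a similar way in~\cite{Montgomery17}.
Here, we need to do so using few layers.
Let $\norm{\bfZ}$ denote the largest modulus of an entry of $\bfZ$.

\begin{lemma}
\label{lem.route}
Let $\bfZ\in\bbR^{\calC\times\calC}$ vanish on the reserved pairs and have zero row and column sums.
Then $\bfZ$ is the total effect of transfers in $\rmO(k^2(\norm{\bfZ}+q_0^6))$ layers, each having $a\in[0,1]$ and $(c',e')$ free.
\end{lemma}

\begin{proof}
Since its rows and columns sum to zero,
\begin{equation*}
\bfZ=\abs{\calC}^{-2}\sum_{c,c',e,e'}\bfZ(c,e)(\bfdelta_c-\bfdelta_{c'})(\bfdelta_e-\bfdelta_{e'})^\rmT.
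\end{equation*}
Call a quadruple \textit{admissible} if all four pairs in $\set{c,c'}\times\set{e,e'}$ are free.
The sum $\bfZ_1$ of the inadmissible terms has zero row and column sums.
It vanishes on the reserved pairs, because $\bfZ$ and the admissible terms do.
At a free pair, the terms in which that pair is $(c,e)$, $(c',e)$, $(c,e')$ and $(c',e')$ contribute at most $3\delta$, $2\delta$, $2\delta$ and $2\delta$ times $\norm{\bfZ}$, respectively.
Thus $\norm{\bfZ_1}\leq\frac12\norm{\bfZ}$.
Iterating, we write $\bfZ$ as a sum over admissible quadruples, with coefficients of modulus at most $2\norm{\bfZ}\abs{\calC}^{-2}$.

Next, write $\bfdelta_c-\bfdelta_{c'}$ as a telescoping sum.
We first make \textit{fine steps}, which add distinct powers of $2$ to the fine component in increasing order, and then one \textit{coarse step}, which changes only the coarse component.
A given step is used by at most $\mu\abs{\calC}$ pairs $(c,c')$, where $\mu=1$ for a fine step and $\mu=q_0^{-3}$ for a coarse step.
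Do the same for $\bfdelta_e-\bfdelta_{e'}$.
The resulting products of two steps are admissible.
Reversing the first step when a coefficient is negative, we obtain coefficients in $[0,4\norm{\bfZ}\mu\mu']$.
Each type therefore needs at most $3\lceil4\norm{\bfZ}\mu\mu'\rceil$ layers.
A type has exactly one quadruple with a given $(c,e)$, and there are $\rmO(k)$ fine steps and at most $q_0^3$ coarse steps from any class.
Summing over the types gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.bulk}]
We begin with $B$ layers, whose tilings are chosen as we go.
Regardless of these choices, each class has $Q(1-\delta)\abs{\calC}\lambda_0/m$ vectors, each free pair has total weight $Q\lambda_0$, and reserved pairs have no edges.

\textit{Filling the reserved pairs.}
There are seven orbits of reserved pairs of coarse components, and each has a stabilizer of order at least $q_0-1$.
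For each $i<j$ and each orbit, choose a type with $(c',e')$ in that orbit, and devote $5\lceil Q/(q_0-1)\rceil$ layers to it.
At least $Q$ transfers are now available for each reserved pair $(c',e')$.
If $a=\bfA_{ij}(c',e')$ is imaginary, perform $Q$ of them with this $a$.
Otherwise, perform $Q$ twin transfers for just one of $(c',e')$ and $(\overline{c'},\overline{e'})$.
Every reserved pair now has exactly $Q$ edges, with the values required in (b).

\textit{Balancing the free pairs.}
For $i<j$, let $\bfZ$ be zero on the reserved pairs, and be $Q\lambda$ minus the current total weight on the free pairs.
Then $\norm{\bfZ}=\rmO(Q/q_0)$.
Each row and column still has total weight $Q(1-\delta)\abs{\calC}\lambda_0$, and so~\eqref{eq.lines} implies that $\bfZ$ has zero row and column sums.
After applying Lemma~\ref{lem.route} in new layers, every free pair has total weight $Q\lambda$.
So far, the number of layers used is
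\begin{equation*}
\rmO\bigl(k^4(Bf^2q_0^{-1}+q_0^6)\bigr)=\rmO(B/k),
\end{equation*}
which is at most $\frac B2$.
Give all remaining layers a common tiling.

\textit{Pairing the edges.}
For a given free pair in two given bases, the number of irregular default slots is
\begin{equation*}
H:=Q\bigl[1-(1-\tfrac hq)^2\bigr]\in\bigl[\tfrac{Qh}q,\tfrac{2Qh}q\bigr].
\end{equation*}
List the weights of its irregular light edges, along with those of its block edges, including modified ones, whose weight is not $1$.
These weights lie in $[0,\lambda]$.
There are at most $2Q/q+\rmO(mB)$ of them, since the pair lies in one cell of each layer and is $(c',e')$ for at most $B$ of the transfers from Lemma~\ref{lem.route}.
We pad the list to length $t:=3Q/q$.
The unlisted edges are $Q-H$ regular light edges and some edges of weight $1$.
Thus the sum of the list is $Q\lambda-(Q-H)\theta\equiv H\lambda\bmod1$.
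Also, $H\geq mk(t+m)$ by our choice of $h$.

Now take $16$ copies of the whole system, regarding the copies as new layers.
Every free pair lies in exactly one tuple of the common tiling.
For each such tuple, apply Theorem~\ref{thm.local} to the lists of its $\binom k2$ pairs.
This requires at most $2kH$ blocks, and at least $8Q/m^2\geq2kH$ unused blocks lie on that tuple.
It does not change the total weight of any pair of classes.
A free pair has total weight $16Q\lambda$, and now consists of $16H$ pairs of weight $\lambda$, $16(Q-H)$ regular light edges, and some block edges of weight $1$.
The number of the latter must therefore be $16(Q-H)$.

Declare all marked, modified and reassigned vectors to be special.
The system is then a direct sum in which each summand has at most $24s_0$ special vectors.
Any block edge with no special end is among the remaining edges of weight $1$, and by Lemma~\ref{lem.cell}(c) its default slot holds a regular light edge.
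Pair these two edges.
Pair the other remaining edges of weight $1$ with the other regular light edges arbitrarily.
We now have $16Q$ pairs of total weight $\lambda$, none of which contains two light edges.
One member of a pair may have weight zero, in which case it is simply absent.

\textit{Correcting the phases.}
All edges in free pairs are real or imaginary.
Choose $\alpha_0\in\bbF_{2k}$ distinct from $\alpha_1,\dotsc,\alpha_k$, and take a copy of the whole system for each $v\in\bbF_{2k}$.
In that copy, multiply the ends of the edges in reserved pairs by $\rmi^{\tr(\alpha_0v)}$, and every other vector in basis $l$ by $\rmi^{\tr(\alpha_lv)}$.
Edges in reserved pairs keep their values, while every other edge is real in exactly half of its copies.
For each of our pairs, we can thus match the copies of its two edges so that real edges meet imaginary ones.
When a pair was formed from a common default slot, we match within each copy, as permitted by Lemma~\ref{lem.cell}(a).

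There are now $32kB$ layers and $32kQ=\abs{\calS}$ slots.
Each reserved pair of classes has $\abs{\calS}$ edges, which we assign to distinct slots.
Each free pair of classes has $\abs{\calS}$ pairs of edges.
We assign those that contain a light edge to the default slot of that edge, and the others bijectively to the slots that remain.
Every edge with no special end is then in its default slot.
\end{proof}

\section{A sparse system with exceptional vectors}

The systems of the previous section lead only to highly divisible dimensions.
We now construct the smaller summand, which has $r$ additional vectors in each basis.
These must meet every class, while all other edges must stay within the reserved pairs.
We begin with a fact about power sums, which we prove using the standard method for placing the roots of a polynomial on the unit circle.

\begin{lemma}
\label{lem.nodes}
For any $\beta\in(0,1)$ and integers $r\geq1$, $t\geq2r$, there are unimodular $\zeta_1,\dotsc,\zeta_t$ such that $\sum_x\zeta_x^a=\beta$ for $a=1,\dotsc,r-1$.
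\end{lemma}

\begin{proof}
Let $P$ be the Taylor polynomial of $(1-z)^\beta$ of degree $r-1$.
Its nonconstant coefficients are negative with sum greater than $-1$, and so $P$ has no roots in the closed unit disk.
By the maximum principle, $\abs{z^tP(1/z)}<\abs{P(z)}$ when $\abs{z}<1$.
The palindromic polynomial $P(z)+z^tP(1/z)$ therefore has no roots inside the unit circle, and so has none outside it.
We may thus write it as $\prod_{x=1}^t(1-\zeta_xz)$.
It agrees with $(1-z)^\beta$ modulo $z^r$, and comparing logarithms gives the result.
\end{proof}

\begin{theorem}
\label{thm.core}
Let $2k$ divide $V$, and assume a resolvable $\TD(k,V)$ exists.
Let $d,M,r,\nu$ be positive integers with
\begin{equation*}
d=\abs{\calC}M+r,\quad 4q_0^2\leq r\leq\tfrac V6,\quad r<\sqrt d\leq2kM,\quad\nu\leq V.
\end{equation*}
Then there is a system, each of whose bases consists of $r$ \emph{exceptional} vectors and $\nu$ vectors in each class, with the following properties.
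\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item Exceptional vectors from distinct bases have $\abs{\ip{\bfx}{\bfy}}^2=\frac1d$.
\item An exceptional vector has exactly one edge to each class of each other basis, and this edge has $\abs{\ip{\bfx}{\bfy}}^2=\frac Md$.
\item There is at most one edge between class $c$ of basis $i$ and class $e$ of basis $j$.
Let $\bfY_{ij}(c,e)$ be its inner product, or zero if there is none.
Then $\bfY_{ij}$ vanishes on the free pairs, and $\bfY_{ij}(\bar{c},\bar{e})=\overline{\bfY_{ij}(c,e)}$ whenever $\bfY_{ij}(c,e)$ is not real.
\end{enumerate}
\end{theorem}

\begin{proof}
We first treat $\nu=1$.
A \textit{site} is a coset in $\calC$ of the subgroup of $\bbZ_V$ of order $2k$.
The \textit{district} of a site is the pair $(a_2,a_3)$ formed by the last two coordinates of its coarse component.
Call two districts \textit{adjacent} if they agree in at least one coordinate.
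Order the districts, starting at $(0,0)$, so that consecutive ones are adjacent, and order the set $\calX$ of sites accordingly.
Write $\abs{\calX}+1=\ell r+t$ with $2r\leq t<3r$.
Partition $\calX$ into consecutive intervals $\calX_*,\calX_0,\calX_1,\dotsc,\calX_{r-1}$ of sizes $t,\ell-1,\ell,\dotsc,\ell$.
Each district has $\abs{\calX}/q_0^2\geq\max\set{6r,4\ell}$ sites.
Thus $\ell\geq2$, the set $\calX_*\cup\calX_0$ lies in district $(0,0)$, and each $\calX_a$ meets at most two consecutive districts.

\textit{A flat frame.}
Let $\bfu(\phi)\in\bbC^r$ have entries $\exp(\rmi(s-\frac{r-1}2)\phi)$ for $s=0,\dotsc,r-1$.
Inner products between such vectors are real, and $\bfe_a:=r^{-\frac12}\bfu(2\pi a/r)$ defines an orthonormal basis $\set{\bfe_a}_{a=0}^{r-1}$.
For $x\in\calX_a$, let $\bfu_x:=\sqrt r\,\bfe_a$.
For $x\in\calX_*$, let $\bfu_x:=\bfu(\arg\zeta_x)$, where the $\zeta_x$ are given by Lemma~\ref{lem.nodes} with $\beta=1-\frac r{2kM}$.
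The off-diagonal entries of $\sum_x\bfu_x^{}\bfu_x^*$ then equal $\beta-1$.
Letting $w:=2kM/d$ and $z:=r/\sqrt d$, we obtain
\begin{equation*}
w\sum_{x\in\calX}\bfu_x^{}\bfu_x^*=\bfI-\tfrac rd\bfJ=\bfI-z^2\bfe_0^{}\bfe_0^*.
\end{equation*}
The vectors $\bfv_a\in\bbR^\calX$ given by $\bfv_a(x):=\sqrt w\ip{\bfe_a}{\bfu_x}$ are therefore orthogonal.
They have unit norm, except that $\norm{\bfv_0}^2=1-z^2$.
Fix $x_0\in\calX_0$, and decrease $\bfv_0(x_0)$ from $\sqrt{rw}$ to $[rw-z(1-z)]^{\frac12}$, which is positive since $rw\geq z$.
The vectors remain orthogonal, and now $\norm{\bfv_0}^2=1-z$.

\textit{A sparse complement.}
Each $\bfv_a$ is supported on $\calX_a\cup\calX_*$.
Its restrictions to these two sets are nonzero, the latter because $\sum_{x\in\calX_*}\bfu_x^{}\bfu_x^*=(t-\beta)\bfI+\beta\bfJ$ is invertible.
All $2r$ restrictions are mutually orthogonal.
The orthogonal complement of $\set{\bfv_a}_{a=0}^{r-1}$ thus has a real orthonormal basis that consists of $t-r$ vectors supported on $\calX_*$ and, for each $a$, $\abs{\calX_a}-1$ vectors supported on $\calX_a$ and one supported on $\calX_a\cup\calX_*$.
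Place the vectors of the first two kinds at distinct sites of the sets that support them.
For each $a$, the districts that meet $\calX_a$ share a coordinate, and so some district is adjacent both to them and to $(0,0)$.
Place the $r$ vectors of the last kind at distinct sites in these districts.

\textit{The bases.}
Take the direct sum of $k$ copies of $\bbC^\calX$, indicated by superscripts, and the line spanned by a unit vector $\bfo$.
Let $\bfp_0^i:=\bfv_0^i+\sqrt z\,\bfo$, and $\bfp_a^i:=\bfv_a^i$ for $a\neq0$.
For each $i$, the following vectors form an orthonormal basis:
\begin{itemize}
\item the exceptional vectors $\bfpsi_s^i:=\sum_a\bfe_a(s)\bfp_a^i$ for $s=0,\dotsc,r-1$;
\item the vector $\bfq^i:=\sqrt{1-z}\,\bfo-\sqrt{z/(1-z)}\,\bfv_0^i$, placed at $x_0$;
\item the $i$th copy of the complement above, placed as above;
\item the vectors $\bfdelta_x^j$ for $j\neq i$ and $x\in\calX$, where $\bfdelta_x^j$ is placed at $x$.
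\end{itemize}
The number of vectors at a site is at most $k+2$, and does not depend on $i$.
Increase it to $2k$ by adjoining new dimensions, each spanned by a unit vector that is common to all $k$ bases.
Every edge between nonexceptional vectors is real, and joins sites in adjacent districts.

For $i\neq j$ we have $\ip{\bfpsi_s^i}{\bfpsi_{s'}^j}=\frac zr=d^{-\frac12}$, giving (a).
At a site $x\neq x_0$, the only vector of basis $j$ that is not orthogonal to $\bfpsi_s^i$ is $\bfdelta_x^i$, and their inner product is $\sqrt w\,\bfu_x(s)$.
At $x_0$ there are two such vectors, namely $\bfq^j$ and $\bfdelta_{x_0}^i$.
Their inner products with $\bfpsi_s^i$ are real, and have squares $z(1-z)/r$ and $w-z(1-z)/r$.

Identify each site with the additive group of $\bbF_{2k}$, in such a way that twins differ by $1$.
In each basis, label the $2k$ vectors at that site as $\bfy_\chi$, where $\chi$ ranges over the characters of this group.
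Let $\varepsilon_\chi$ be $1$ if $\chi(1)=1$, and be $\rmi$ otherwise.
At $x_0$ in basis $j$, choose the labels so that $\bfq^j$ has $\varepsilon_\chi=1$ and each of the $k-1$ vectors $\bfdelta_{x_0}^i$ has $\varepsilon_\chi=\rmi$.
Now replace the $\bfy_\chi$ by the orthonormal vectors
\begin{equation*}
(2k)^{-\frac12}\sum_\chi\varepsilon_\chi\chi(c)\bfy_\chi,
\end{equation*}
one for each class $c$ in the site.
Since $\frac w{2k}=\frac Md$, (b) follows from~\eqref{eq.merge}.
Passing from $c$ to $\bar{c}$ conjugates these coefficients, giving (c).

Finally, suppose $\nu>1$.
For each $(a_1,a_2,a_3)\in\bbF_{q_0}^3$ and each tuple $(y_l)_{l=1}^k$ in $\nu-1$ parallel classes of a resolvable $\TD(k,V)$, adjoin a new unit vector that is common to all bases.
In basis $l$, assign it to the class $(a_1,a_2+\alpha_l,a_3+\alpha_l,y_l)$.
Each class gains $\nu-1$ vectors.
The new edges lie in distinct reserved pairs whose districts are not adjacent, and so (c) still holds.
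\end{proof}

\section{Mutually unbiased bases in arbitrary dimension}

Let $g$ be the value of $\abs{\Gamma}$ that Theorem~\ref{thm.spread} gives for the systems of Theorem~\ref{thm.bulk}, and define
\begin{equation*}
G:=gq_0^3,\qquad\kappa:=G(1-\delta)\lambda_0/m,\qquad\eta:=(10\kappa g)^{-1}.
\end{equation*}
These numbers depend only on $k$.
Since $s_0$ is an absolute constant, $g$, $G$, $\kappa$ and $\eta^{-1}$ are bounded by a fixed power of $k$.
We first show that every large $d$ can be written in the form that we need.

\begin{lemma}
\label{lem.numbers}
There is an absolute constant $A$ with the following property.
If $d\geq k^A$ and $n_*:=(\kappa d/G)^{\frac12}$, then $d=GVn+r$ for some positive integers $V,n,r$, where $2k$ divides $V$, there is a Hadamard matrix of order $n$, and
\begin{equation*}
1+\eta\leq\tfrac n{n_*}\leq1+2\eta,\qquad\tfrac n{50\kappa}\leq r\leq\tfrac n{25\kappa}.
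\end{equation*}
\end{lemma}

\begin{proof}
Choose $2^a\in[d^{2/5},2d^{2/5})$, and consider the integers $s$ for which $n=2^as$ lies in the stated range.
Below, $k^{\rmO(1)}$ denotes a factor that lies between two fixed powers of $k$.
Both the size of $s$ and the number $L$ of its values are $d^{1/10}k^{\rmO(1)}$.
By Lemma~\ref{lem.known}, each such $n$ is the order of a Hadamard matrix.
Let $X:=d/(2kG2^a)$ and $\varepsilon:=(100kG\kappa)^{-1}$.
Taking $V:=2k\lfloor X/s\rfloor$, it suffices to find $s$ for which the fractional part of $X/s$ lies in $[\varepsilon,2\varepsilon]$.

Van der Corput's estimate~\cite[Theorem~5.13]{Titchmarsh86} states that if $\abs{F^{(6)}}$ is within a constant factor of $\Lambda$ on an interval of length $L\geq1$, then the sum of $\exp(2\pi\rmi F(s))$ over the integers in that interval is $\rmO(L\Lambda^{1/62}+L^{15/16}\Lambda^{-1/62})$.
For $F(s)=jX/s$ we have $\Lambda=jd^{-1/10}k^{\rmO(1)}$.
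When $1\leq j\leq J:=\lfloor d^{1/20}\rfloor$, the corresponding average $E_j$ thus has modulus at most $d^{-1/1240}k^{\rmO(1)}$.
By the Erd\H{o}s--Tur\'an inequality~\cite[Chapter~2]{KuipersN74}, the discrepancy of the numbers $X/s$ modulo $1$ is $\rmO(J^{-1}+\sum_{j\leq J}\abs{E_j}/j)$.
This is less than $\varepsilon$ once $A$ is large enough.
\end{proof}

\begin{theorem}
\label{thm.main}
There is an absolute constant $c>0$ such that, for every $d\geq2$, the space $\bbC^d$ contains at least $d^c$ mutually unbiased bases.
\end{theorem}

\begin{proof}
Let $A$ be a sufficiently large absolute constant, and let $k$ be the largest power of $2$ with $k^A\leq d$.
We show that $N(d)\geq k$ when $d$ is large.
The remaining values of $d$ are then covered by~\eqref{eq.classical} after decreasing $c$.

\textit{Parameters.}
Take $V,n,r$ from Lemma~\ref{lem.numbers}.
Then $\log_2V\leq k$ and $V\geq n_*/(2\kappa)$, and so a resolvable $\TD(k,V)$ exists by Lemma~\ref{lem.known}.
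Let
\begin{equation*}
\lambda:=\tfrac{mn^2}d,\qquad n_0:=\kappa V=\tfrac gm(1-\delta)\abs{\calC}\lambda_0,\qquad\nu:=g(n-n_0),\qquad M:=gn.
\end{equation*}
Here $n_0$ is an integer, since $(1-\delta)\abs{\calC}$ is an integer and both $m$ and $q^2$ divide $g$.
As $\lambda=(1-\delta)\lambda_0(n/n_*)^2$ and $\eta\leq q_0^{-1}$, we have $\abs{\lambda-\lambda_0}\leq10q_0^{-1}$.
Since $0\leq n_*^2/n-n_0\leq2k\kappa$, we also have $0<n-n_0\leq5\eta n_*$, and so $1\leq\nu\leq V$.
Finally, $d=\abs{\calC}M+r$, and the inequalities $4q_0^2\leq r\leq\frac V6$ and $r<\sqrt d\leq2kM$ follow from the bounds on $r$ and the fact that $n=(\lambda d/m)^{\frac12}$.

\textit{The two systems.}
Take the system of Theorem~\ref{thm.core}.
Expanding the $\nu$ vectors of any one class in another basis shows that each row and column of $\bfY_{ij}$ satisfies $\sum\abs{\bfY_{ij}(c,e)}^2=\nu-rM/d$.
Thus,
\begin{equation}
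\label{eq.energy}
\tfrac m{g^2}\textstyle\sum\abs{\bfY_{ij}(c,e)}^2=\tfrac mg\bigl[n(1-\tfrac rd)-n_0\bigr]=\abs{\calC}\lambda-(1-\delta)\abs{\calC}\lambda_0.
\end{equation}
For each reserved pair, define
\begin{equation*}
\bfA_{ij}(c,e):=\rmi\,\tfrac{\bfY_{ij}(c,e)}{\abs{\bfY_{ij}(c,e)}}\bigl[\lambda-\tfrac m{g^2}\abs{\bfY_{ij}(c,e)}^2\bigr]^{\frac12},
\end{equation*}
where the quotient is taken to be $1$ if $\bfY_{ij}(c,e)=0$.
Each row and column has $\delta\abs{\calC}$ reserved pairs, and so~\eqref{eq.energy} gives~\eqref{eq.lines}.
The condition on twins follows from Theorem~\ref{thm.core}(c).
We may therefore apply Theorem~\ref{thm.bulk}, followed by Theorem~\ref{thm.spread}.

\textit{The bases.}
Form the direct sum of the system of Theorem~\ref{thm.core} and one copy of the system of Theorem~\ref{thm.bulk} for each $p\in\calP$.
We divide the nonexceptional vectors of each basis into groups indexed by $(c,\gamma)\in\calC\times\Gamma$.
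If $\bfx$ lies in class $c$ of the system of Theorem~\ref{thm.bulk}, put its $p$th copy in the group $(c,\pi_\bfx(p))$.
The fibers of $\pi_\bfx$ have size $g/\abs{\calS}$, and so each group receives $n_0$ vectors.
Next, split the $\nu$ vectors in class $c$ of the other system into $n-n_0$ sets of size $g$.
Apply a normalized Hadamard matrix of order $g$ to each set, and put one of the resulting vectors in each group $(c,\gamma)$.
Every group now has $n$ orthonormal vectors, to which we apply a normalized Hadamard matrix of order $n$.
Together with the exceptional vectors, this yields $k$ orthonormal bases of size $\abs{\calC}gn+r=d$.

Consider a vector from group $(c,\gamma)$ of basis $i$ and one from group $(e,\gamma')$ of basis $j$.
By Theorem~\ref{thm.spread}, the contribution of the copies indexed by $\calP$ to their inner product is a sum of terms $\pm\frac1n\ip{\bfx}{\bfy}$, one for each edge between $c$ and $e$ in the slot $\sigma_{ij}(\gamma,\gamma')$.
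The other system contributes $\pm\frac1{gn}\bfY_{ij}(c,e)$.
If $(c,e)$ is free, then Theorem~\ref{thm.bulk}(a) and~\eqref{eq.merge} show that the inner product has squared modulus $\frac\lambda{mn^2}=\frac1d$.
If $(c,e)$ is reserved, then Theorem~\ref{thm.bulk}(b) and~\eqref{eq.merge} give
\begin{equation*}
\tfrac1{mn^2}\bigl[\abs{\bfA_{ij}(c,e)}^2+\tfrac m{g^2}\abs{\bfY_{ij}(c,e)}^2\bigr]=\tfrac\lambda{mn^2}=\tfrac1d.
\end{equation*}
By Theorem~\ref{thm.core}(b), the squared modulus between an exceptional vector and a nonexceptional vector from another basis is $\frac1{gn}\frac Md=\frac1d$.
The case of two exceptional vectors is Theorem~\ref{thm.core}(a).
These $k$ bases are therefore mutually unbiased.
\end{proof}

Together with~\eqref{eq.classical}, this shows that $\log N(d)$ has the same order of magnitude as $\log d$.
The exponent $c$ given by our proof is very small, and the construction says nothing new in small dimensions.
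We have not tried to optimize it, and the value of $\liminf_{d\rightarrow\infty}\log N(d)/\log d$ remains open.

\end{document}
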